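# The conductor formula for correspondences, and ε-constants of arbitrary finite group actions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Bloch's conductor formula for every algebraic correspondence on a regular proper flat scheme over a complete discrete valuation ring of mixed characteristic with algebraically closed residue field. There is no restriction on the dimension or on the closed fibre. We deduce an extension of the Chinburg–Pappas–Taylor formula for $|\varepsilon(X)|$ to arbitrary, possibly wild, finite group actions.

## 1. Introduction

### 1.1. Previous results

Let $X$ be regular, projective and flat over $\mathbf Z$, of pure relative dimension $d$. A Kähler metric defines a class $\Omega\in\widehat K_0(X)$ lifting $\Omega^1_{X/\mathbf Z}$. Write $\chi_Q$ for the Arakelov degree of the determinant of cohomology with its Quillen metric. Chinburg, Pappas and Taylor [CPT1] conjectured that

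$$-\log|\varepsilon(X)|=\sum_{i=0}^d(-1)^i\chi_Q(\lambda^i\Omega).\tag{1}$$

They showed that (1) is equivalent to Bloch's conductor formula. They proved both when the fibres have strict normal crossings with multiplicities prime to the residue characteristic. They also suggested that (1) should extend to motives, for example to varieties with a group action.

The best results known to me are the following.

* **The identity correspondence.** Bloch's formula is due to Bloch [Bl] for $d=1$, to Kato–Saito [KS1] when the reduced closed fibre has normal crossings, and to Saito [Sa2] for projective families in equal characteristic. Beraldo–Pippi [BP] proved it in general, so (1) is now known.
* **Automorphisms.** Abbes [Ab] proved the analogous fixed point formula for arithmetic surfaces. An equivariant version of (1) is proved in [CPT2] for tame actions, under the above hypotheses on the fibres.
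* **Correspondences.** Kato–Saito [KS1] proved a logarithmic formula for the Swan conductor of a correspondence, on a model whose reduced closed fibre has simple normal crossings.

We treat all correspondences on all regular proper models.

### 1.2. The local theorem

Let $O$ be a complete discrete valuation ring with uniformizer $\pi$, fraction field $K$ of characteristic $0$, and algebraically closed residue field $k$ of characteristic $p>0$. Put $S=\operatorname{Spec}O$. Products are over $S$. Étale cohomology has coefficients $\Lambda=\mathbf Q_\ell$ with $\ell\ne p$, and $\operatorname{Tr}$ denotes the alternating trace. Tate twists are omitted until §7.

Let $X$ be regular, proper and flat over $S$, of pure dimension $n=d+1$. An $n$-cycle $\Gamma$ on $X\times X$ acts by $x\mapsto \mathrm{pr}_{2*}(\mathrm{pr}_1^*x\cap\Gamma)$ on $H^*(X)=H^*(X_k)$ and on $H^*(X_{\bar K})$; see §2. Following [KS1], put

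$$\operatorname{Sw}(\Gamma)=\frac1{[L:K]}\sum_{\tau\in P_{L/K}}\operatorname{sw}_{L/K}(\tau)\operatorname{Tr}(\tau\Gamma\mid H^*(X_{\bar K})).$$

Here $L/K$ is a sufficiently large finite Galois extension, $P_{L/K}$ is its wild inertia group, and $\operatorname{sw}_{L/K}$ is its Swan character. Put

$$\operatorname{Art}(\Gamma)=\operatorname{Tr}(\Gamma\mid H^*(X_{\bar K}))+\operatorname{Sw}(\Gamma)-\operatorname{Tr}(\Gamma\mid H^*(X_k)).$$

For a coherent sheaf $\mathcal F$ on $X\times X$, the Kato–Saito localized intersection number with the diagonal is

$$\theta(\mathcal F)=\chi\bigl(\mathcal Tor_{2m}(\mathcal O_\Delta,\mathcal F)\bigr)-\chi\bigl(\mathcal Tor_{2m+1}(\mathcal O_\Delta,\mathcal F)\bigr),\qquad m\gg0,$$

where $\chi=\sum(-1)^i\operatorname{length}_O H^i$. For a cycle, put $\theta(\sum n_W[W])=\sum n_W\theta(\mathcal O_W)$.

**Theorem A.** *For every $n$-cycle $\Gamma$ on $X\times X$,*

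$$\theta(\Gamma)=-\operatorname{Art}(\Gamma).$$

The cycle may have components in the closed fibre. The case $\Gamma=\Delta$ is Bloch's formula, of which we obtain a proof independent of [BP]. Graphs give a fixed point formula for all $S$-endomorphisms, in every dimension.

### 1.3. The global theorem

Let $X/\mathbf Z$ be as in §1.1, with an action of a finite group $G$. Let $V$ be a complex representation of $G$ with character $\psi$. The conductor $A(X,V)$ and the constant $\varepsilon(X,V)$ of the Artin–Hasse–Weil $L$-function are recalled in §7.

For $g\in G$ with graph $\Gamma_g$, put $\mathcal T_q(g)=\mathcal Tor_q^{X\times_{\mathbf Z}X}(\mathcal O_\Delta,\mathcal O_{\Gamma_g})$. For large $q$ this sheaf is supported on finitely many closed fibres. Its Arakelov Euler characteristic is therefore $\chi_Q=\sum(-1)^i\log\#H^i$. Put

$$\Theta(g)=\chi_Q(\mathcal T_{2m}(g))-\chi_Q(\mathcal T_{2m+1}(g)),\qquad m\gg0.$$

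**Theorem B.** *With no hypothesis on the action or on the fibres,*

$$\log A(X,V)=-\frac1{|G|}\sum_{g\in G}\psi(g)\Theta(g),$$

$$-\log|\varepsilon(X,V)|=\frac{\dim V}{|G|}\sum_{i=0}^d(-1)^i\chi_Q(\lambda^i\Omega)+\frac{d+1}{2|G|}\sum_{g\ne1}\psi(g)\Theta(g).$$

*If the fixed scheme $X^g$ is Artinian, then $\Theta(g)=\log\#H^0(X^g,\mathcal O)$.*

For $G=1$ this is (1). For $d=0$ it is Artin's formula for the conductor of a Galois representation. A consequence for Artin characters is given in §7.3.

We do not treat the non-proper or equal characteristic cases, which [BP] covers for the diagonal. Nor do we treat the signs of ε-constants, which [CPT2] determines for symplectic characters in the tame case.

### 1.4. Method

Both sides of Theorem A behave like traces, so an alteration reduces the theorem to a semistable scheme. This step turns the diagonal into a more general correspondence. On a semistable scheme we compare $\theta$ with its logarithmic version. The difference involves intersection numbers on the strata of the closed fibre, and Proposition 5.1 identifies their alternating sum with the trace on $H^*(X_k)$.

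The logarithmic blow-up comes from [KS1]. Proposition 5.1 is an arithmetic counterpart of the trace formula for open varieties in [KS2], and its use of spectral sequences follows the spirit of [Sa1]. The view of Bloch's number as a trace is central to [TV] and [BP].

## 2. Results used

**(E) Étale cycle classes** ([ILO, XVI–XVII], [DJK]; for Chow groups over $S$, [Fu, Ch. 20]). For a proper scheme $z:Z\to S$, put $\omega_Z=z^!\Lambda[2]$. This is a dualizing complex. By absolute purity, $\omega_Z=\Lambda[2m]$ if $Z$ is regular of pure dimension $m$.

There are cycle maps $\mathrm{CH}_m(Z)\to H^{-2m}(Z,\omega_Z)$. They are compatible with proper push-forward and with refined Gysin maps for local complete intersection (lci) morphisms, including intersection with divisors. The usual projection and base change formulas hold. Between regular schemes, the Gysin pull-back is the ordinary pull-back on cohomology. This defines the action of correspondences used above.

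**(G) Sheaves and cycles** ([KS1, §2], [Fu, Chs. 18, 20]). Modulo classes of sheaves of smaller dimension, proper push-forward and derived lci pull-back on $G_0\otimes\mathbf Q$ agree with the corresponding operations on cycles. Likewise, tensoring with the Koszul complex of a section of a line bundle agrees with intersecting with its pseudo-divisor.

**(J) Alterations** ([dJ, Theorem 6.5]). An integral proper flat $S$-scheme has an alteration that is projective and strictly semistable over the integers $O'$ of a finite extension of $K$. Such a scheme is Zariski locally smooth over $O'[t_1,\dots,t_r]/(t_1\cdots t_r-\pi')$, where $\pi'$ is a uniformizer.

We write $H_q=H^{-q}$. Call $M\in D^-_{\rm coh}(Z)$ *periodic* if, for $q\gg0$, the sheaf $H_q(M)$ is supported on the closed fibre and has a finite filtration whose graded pieces depend, up to isomorphism, only on the parity of $q$.

**(K1) Localized intersections** ([KS1, Theorem 3.2.1, §3.4, §5.1]). For $\mathcal F\in D^b_{\rm coh}(X\times X)$, the complex $L\Delta^*\mathcal F$ is periodic. More precisely, its high homology sheaves are modules on the non-smooth locus, and $H_{q+2}\simeq H_q\otimes\mathcal L$ for a line bundle $\mathcal L$ that is trivial on the reduced non-smooth locus.

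The number $\theta$ is additive on $G_0(X\times X)$ and vanishes on sheaves of dimension $<n$. It therefore factors through $\mathrm{CH}_n$ on cycles. Moreover, $\theta(\Delta)$ is $(-1)^n$ times the degree of Bloch's localized Chern class $c_n^{X_k}(\Omega^1_{X/S})$.

**(K2) The logarithmic formula** ([KS1, §§5.2–5.4, Theorem 6.3.1]). Let $Y$ be regular, proper and flat over $S$, of pure dimension $n$. Suppose its reduced closed fibre has simple normal crossings, with components $D_i$. Locally write $\pi=\gamma\prod t_i^{m_i}$, where $t_i$ defines $D_i$ and $\gamma$ is a unit. On $Y\times Y$, write $t_i,\gamma$ for functions from the first factor and $t_i',\gamma'$ for those from the second.

Let $Q\to Y\times Y$ be obtained by adjoining units $u_i$ with $t_i'=u_it_i$. The *log product* is the closed subscheme

$$Q'=\Bigl\{(\gamma'/\gamma)\prod u_i^{m_i}=1\Bigr\}\subset Q.$$

Both schemes have generic fibre $Y_K\times_KY_K$, and the diagonal lifts to $\delta':Y\to Q'$. Let $W\subset Q'$ be integral, closed, flat over $S$ and of dimension $n$. Then $M=L\delta'^*\mathcal O_W$ is periodic, and

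$$\chi(H_{2m}M)-\chi(H_{2m+1}M)=-\operatorname{Sw}([W_K]),\qquad m\gg0.$$

The left side is invariant under exchanging the factors, so the variance convention for correspondences does not matter.

## 3. Mean Euler characteristics

Let $C$ be a bounded above complex of $O$-modules with finitely generated homology. We say that $\mu(C)$ *is defined* if the lengths of $H_q(C)$ are bounded for $q\ge q_0$ and the limit

$$\mu(C)=\lim_{N\to\infty}\frac2N\sum_{q=q_0}^N(-1)^q\operatorname{length}H_q(C)$$

exists. If $\mu$ is defined on two vertices of a distinguished triangle, then it is defined on the third and is additive. Indeed, truncating the long exact sequence produces a bounded error. Write $\mu(Z,M)=\mu(R\Gamma(Z,M))$.

**Lemma 3.1.** *Let $Z$ be separated of finite type over $S$. Let $M$ be periodic, and let $\mathcal F$ be perfect with proper support. Then, for $m\gg0$,*

$$\mu(Z,M\otimes^L\mathcal F)=\chi(H_{2m}M\otimes^L\mathcal F)-\chi(H_{2m+1}M\otimes^L\mathcal F).$$

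*Proof.* Choose $c$ such that $\Phi=R\Gamma(Z,-\otimes^L\mathcal F)$ sends coherent sheaves to complexes with homology in $[-c,c]$. Removing finitely many homology sheaves of $M$ does not affect the assertion. We may therefore assume that the complexes $\Phi(H_qM)$ have uniformly bounded total homology length. For large $q$, their Euler characteristics depend only on the parity of $q$.

Let $M_N$ be the truncation retaining the $H_qM$ with $q\le N$. Then $\Phi(M)$ and $\Phi(M_N)$ have the same homology in degrees $<N-c$. The remaining homology of $\Phi(M_N)$ has bounded total length. Hence the partial sums defining $\mu$ differ by a bounded amount from $\sum_{q\le N}(-1)^q\chi(\Phi(H_qM))$. ∎

In particular, (K1) gives

$$\theta(\mathcal F)=\mu(X,L\Delta^*\mathcal F).\tag{2}$$

**Lemma 3.2.** *Let $Z$ be proper over $S$. Let $v_1,\dots,v_r$ be sections of line bundles, with common zero scheme $\iota:T\to Z$ and Koszul complex $\mathcal K$. Assume*

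$$H_1(\mathcal K)\simeq\mathcal O_T,\qquad H_q(\mathcal K)=0\quad(q\ge2).$$

*Let $D$ be smooth and proper over $k$, of pure dimension $n-r$, and let $\varphi:T\to D\times D$ be an $S$-morphism. Let $W\subset Z$ be integral and closed of dimension $n$, and let $z\in\mathrm{CH}_{n-r}(T)$ be its intersection with the $r$ pseudo-divisors. Then*

$$\mu(Z,\mathcal O_W\otimes^L\iota_*L\varphi^*\mathcal O_{\Delta_D})=\operatorname{Tr}(\varphi_*z\mid H^*(D)).$$

*Proof.* Put $M=L\iota^*\mathcal O_W$. Tensor the triangle $\mathcal O_T[1]\to\mathcal K\to\mathcal O_T$ with $\mathcal O_W$. We obtain an exact sequence of $\mathcal O_T$-modules

$$\cdots\to H_{q-1}M\to H_q(\mathcal K\otimes\mathcal O_W)\to H_qM\to H_{q-2}M\to\cdots.$$

Since $\mathcal K\otimes\mathcal O_W$ is bounded, $M$ is periodic. For $m\gg0$ the sequence gives

$$[H_{2m}M]-[H_{2m+1}M]=\sum_q(-1)^q[H_q(\mathcal K\otimes\mathcal O_W)]\quad\text{in }G_0(T).$$

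By (G), this class is $z$ modulo classes of smaller dimension.

Apply Lemma 3.1 on $T$ and push forward to $D\times D$. There the functional $\chi(-\otimes^L\mathcal O_{\Delta_D})$ vanishes in dimension $<\dim D$, and in dimension $\dim D$ it is the intersection number with the diagonal. The Lefschetz trace formula finishes the proof. ∎

To check the hypothesis on $\mathcal K$ we will use the following. For a $k$-scheme $D$, the derived external product $\mathcal O_D\boxtimes^L_O\mathcal O_D$ has homology

$$\mathcal O_{D\times D}\otimes_k\operatorname{Tor}^O_q(k,k)\simeq\begin{cases}\mathcal O_{D\times D}&q=0,1,\\0&q\ge2.\end{cases}\tag{3}$$

## 4. Reduction to the semistable case

**Proposition 4.1.** *It suffices to prove Theorem A for integral schemes $Y$ that are projective and strictly semistable over some $O'$, regarded as $S$-schemes.*

*Proof.* Let $W\subset X\times X$ be integral of dimension $n$. If its two projections land in different connected components of $X$, both sides vanish. So assume $X$ is connected, and choose an alteration $f:Y\to X$ as in (J). The morphism $f$ is lci, since $X$ and $Y$ are regular.

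Choose an integral closed subscheme $W'\subset Y\times X$ mapping onto $W$, generically finitely of degree $m>0$. Put

$$\Gamma'=(1\times f)^![W']\in\mathrm{CH}_n(Y\times Y).$$

The graph $(1,f):Y\to Y\times X$ is the base change of $\Delta_X$ by $f\times1$. This base change is Tor-independent, because $X\times X$ and its diagonal are both flat over the first factor. Hence

$$L\Delta_X^*R(f\times1)_*\mathcal O_{W'}\simeq Rf_*L\Delta_Y^*L(1\times f)^*\mathcal O_{W'}.$$

By (2), (G) and (K1), we get $m\theta(W)=\theta(\Gamma')$.

Let $u:H^*(Y)\to H^*(X)$ be induced by $W'$. By (E), the cycle $m[W]$ acts as $uf^*$ and $\Gamma'$ acts as $f^*u$. The same holds on geometric generic fibres, where both maps are Galois equivariant. Cyclicity of the trace gives $m\operatorname{Art}(W)=\operatorname{Art}(\Gamma')$. ∎

## 5. A trace formula for the closed fibre

In this section $Y$ and $W$ are regular, projective and flat over $S$, of pure dimension $n$. Their reduced closed fibres are assumed to have simple normal crossings, with components $D_i$ $(i\in I)$ and $W_\kappa$ respectively. Put $D_J=\bigcap_{i\in J}D_i$ and $D_\emptyset=Y$. Let $a,b:W\to Y$ be $S$-morphisms.

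Let $|J|=q$. Let $F_1,\dots,F_q$ be divisors on $W$ whose supports have intersection contained in $a^{-1}D_L\cap b^{-1}D_J$. Their refined intersection product defines a degree-preserving map

$$\langle F_1\cdots F_q\rangle:H^*(D_L)\to H^*(D_J),\qquad x\mapsto b_*(a^*x\cap F_1\cdots F_q).$$

For $q=0$ and $L=\emptyset$ this is $b_*a^*$. By (E), these maps have three properties.

* They are symmetric and multilinear, and vanish if the supports have empty intersection.
* They are compatible with restriction in the source.
* Restricting the target to $D_{J\cup\{j\}}$, for $j\notin J$, amounts to inserting the factor $b^*D_j$.

**Proposition 5.1.** *Suppose there are effective divisors $E_i,A_i,B_i$ with*

$$a^*D_i=E_i+A_i,\qquad b^*D_i=E_i+B_i,\qquad A_i\cap B_i=\emptyset,\qquad \sum_iA_i=\sum_iB_i.$$

*Then*

$$\sum_{J\subset I}(-1)^{|J|}\operatorname{Tr}\Bigl(\bigl\langle\textstyle\prod_{j\in J}E_j\bigr\rangle\Bigm|H^*(D_J)\Bigr)=0.$$

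*Proof.* Let $\jmath:Y_K\to Y$ be the inclusion. The complex

$$\mathcal C_Y=\Bigl[\Lambda_Y\to\bigoplus_{|J|=1}\Lambda_{D_J}\to\bigoplus_{|J|=2}\Lambda_{D_J}\to\cdots\Bigr]$$

resolves $\jmath_!\Lambda$. By proper base change, it gives a spectral sequence

$$\mathsf E_1^{q,r}(Y)=\bigoplus_{|J|=q}H^r(D_J)\ \Longrightarrow\ H^{q+r}(Y,\jmath_!\Lambda)=0.\tag{4}$$

Write elements of $\mathsf E_1^{q,*}$ as alternating cochains $x_{i_1\dots i_q}$, with Čech differential $\partial$.

Call a matrix $C=(C_{ij})_{i,j\in I}$ of divisors on $W$ *admissible* if

$$|C_{ij}|\subset a^{-1}D_i\cap b^{-1}D_j,\qquad\sum_iC_{ij}=b^*D_j.$$

Such a matrix defines an endomorphism of $\mathsf E_1(Y)$ by

$$(T_Cx)_{j_1\dots j_q}=\sum_{i_1,\dots,i_q}\langle C_{i_1j_1}\cdots C_{i_qj_q}\rangle x_{i_1\dots i_q}.$$

Let $\operatorname{str}T_C$ be its trace with signs $(-1)^{q+r}$. We show that this vanishes for one admissible matrix, that it is independent of the matrix, and that for a suitable matrix it is the sum in the statement.

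**Step 1: one matrix has trace zero.** For each $\kappa$ choose $\alpha(\kappa)$ with $a(W_\kappa)\subset D_{\alpha(\kappa)}$. The formula

$$(a^*x)_{\kappa_1\dots\kappa_q}=a^*x_{\alpha(\kappa_1)\dots\alpha(\kappa_q)}$$

defines a map of complexes $a^*\mathcal C_Y\to\mathcal C_W$. It induces a morphism of spectral sequences $\mathsf E(Y)\to\mathsf E(W)$.

We construct a morphism in the other direction by duality. Put $\mathbb D=R\mathcal Hom(-,\Lambda)$, and let $\sigma_{\le q}\mathcal C_Y$ be the quotient complex in degrees $\le q$. Absolute purity gives

$$\mathbb D(\mathcal C_Y^q[-q])=\bigoplus_{|J|=q}\Lambda_{D_J}[-q].$$

This is concentrated in degree $q$. So the tower $\mathbb D(\sigma_{\le q}\mathcal C_Y)$ is the canonical truncation tower $\tau_{\le q}R\jmath_*\Lambda$.

Under the resulting isomorphism $R^q\jmath_*\Lambda\simeq\bigoplus\Lambda_{D_J}$, the generator indexed by $J$ is the cup product of the Kummer classes of local equations of the $D_j$, $j\in J$. This holds up to a sign depending only on $q$. It is the usual form of purity for a normal crossings divisor [ILO, XVI, §3]. The sign is the same on $W$ and cancels below.

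Write $b^*D_j=\sum_\kappa m_{\kappa j}W_\kappa$. The natural map $b^*R\jmath_*\Lambda\to R\jmath_{W*}\Lambda$ respects canonical truncations. By the description with Kummer classes, it is given in degree $q$ by the $q\times q$ minors of $(m_{\kappa j})$.

Apply adjunction and then $\mathbb D$, using $b^!\Lambda=\Lambda$. We obtain maps

$$Rb_*\sigma_{\le q}\mathcal C_W\to\sigma_{\le q}\mathcal C_Y$$

compatible with the triangles of the two towers. They induce a morphism $\mathsf E(W)\to\mathsf E(Y)$. The dual of pull-back between strata is push-forward, so on $\mathsf E_1$ this morphism is

$$(b_*y)_{j_1\dots j_q}=\sum_{\kappa_1,\dots,\kappa_q}m_{\kappa_1j_1}\cdots m_{\kappa_qj_q}\,b_*y_{\kappa_1\dots\kappa_q}.$$

The composite endomorphism of (4) therefore acts on $\mathsf E_1$ as $T_C$, for the admissible matrix

$$C_{ij}=\sum_{\alpha(\kappa)=i}m_{\kappa j}W_\kappa.$$

The alternating trace is the same on every page, and the abutment is zero. Hence $\operatorname{str}T_C=0$.

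**Step 2: the trace is independent of the matrix.** Any two admissible matrices are joined by finitely many moves of the following kind. Take a prime divisor $F$ with $a(F)\subset D_{i'}\cap D_{i''}$ and $b(F)\subset D_j$. Add $F$ to $C_{i'j}$ and subtract it from $C_{i''j}$. Call the result $C'$.

Define $h:\mathsf E_1^{q+1,r}\to\mathsf E_1^{q,r}$ by $(hx)_J=0$ if $j\notin J$, and

$$(hx)_{j\,j_2\dots j_q}=\sum_{i_2,\dots,i_q}\langle F\,C_{i_2j_2}\cdots C_{i_qj_q}\rangle x_{i''\,i'\,i_2\dots i_q}.$$

To compute $h\partial x$, substitute

$$(\partial x)_{i''i'i_2\dots i_q}=x_{i'i_2\dots i_q}-x_{i''i_2\dots i_q}+\sum_{\nu=2}^q(-1)^\nu x_{i''i'i_2\dots\widehat{i_\nu}\dots i_q}.$$

The first two terms contribute $(T_{C'}-T_C)x$. In the term indexed by $\nu$, summing over $i_\nu$ replaces $C_{i_\nu j_\nu}$ by $b^*D_{j_\nu}$. That term is thus $(-1)^\nu$ times the restriction of $(hx)_{j\,j_2\dots\widehat{j_\nu}\dots j_q}$. These terms add up to $-(\partial hx)_{j\,j_2\dots j_q}$. Therefore

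$$T_{C'}-T_C=h\partial+\partial h.$$

On components not containing $j$, both sides are zero. It follows that $\operatorname{str}T_{C'}=\operatorname{str}T_C$.

**Step 3: a matrix with the required trace.** Put $C_{jj}=E_j$. Each prime component of $B_j$ lies in some $A_i$, necessarily with $i\ne j$. Choose one such $i$ and assign the component, with its multiplicity in $B_j$, to $C_{ij}$. The resulting matrix is admissible, and

$$|C_{ij}|\subset|A_i|\cap|B_j|\qquad(i\ne j).$$

The diagonal block of $T_C$ on $H^*(D_J)$ is

$$\sum_{\tau\in\operatorname{Sym}(J)}\operatorname{sgn}(\tau)\Bigl\langle\prod_{j\in J}C_{\tau(j)j}\Bigr\rangle.$$

Suppose $\tau(j)=i\ne j$. Then $\tau(i)\ne i$. The factor $C_{ij}$ is supported in $A_i$, and the factor $C_{\tau(i)i}$ is supported in $B_i$. These are disjoint, so the term vanishes. Only $\langle\prod_{j\in J}E_j\rangle$ remains, which proves the proposition. ∎

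## 6. Proof of Theorem A

Let $Y$ be as in Proposition 4.1. Keep the notation $D_i$, $D_J$, and let $e$ be the degree of $O'$ over $O$. Then

$$\operatorname{div}\pi'=\sum D_i,\qquad\operatorname{div}\pi=e\sum D_i.$$

Put $P=Y\times Y$. Let $\Gamma\subset P$ be integral and closed of dimension $n$.

### 6.1. Vertical cycles

Suppose $\Gamma$ lies in the closed fibre. Then $\Gamma\subset D_i\times Y$ for some $i$. The derived restriction of $\mathcal O_\Delta$ to $D_i\times Y$ is $\mathcal O_{\Delta_{D_i}}$, by flatness over the first factor.

Apply Lemma 3.2 on $D_i\times Y$ to the canonical section of $\mathrm{pr}_2^*\mathcal O(D_i)$. Its hypothesis holds by (3). We get

$$\theta(\Gamma)=\operatorname{Tr}(\mathrm{pr}_2^*D_i\cdot\Gamma\mid H^*(D_i)).$$

Let $u:H^*(D_i)\to H^*(Y)$ be induced by $\Gamma$, and let $r$ be restriction to $D_i$. The right side is $\operatorname{Tr}(ru)=\operatorname{Tr}(ur)=\operatorname{Tr}(\Gamma\mid H^*(Y))$. Since $\Gamma_K$ is empty, this equals $-\operatorname{Art}(\Gamma)$.

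From now on $\Gamma$ is flat over $S$.

### 6.2. The blow-up

The bundle $\mathcal V_i=\mathrm{pr}_1^*\mathcal O(D_i)\oplus\mathrm{pr}_2^*\mathcal O(D_i)$ on $P$ has the section $v_i=(t_i,t_i')$. Let $\mathbb P\to P$ be the fibre product of the bundles of lines in the $\mathcal V_i$, with tautological lines $\mathcal L_i\subset\mathcal V_i$. Let $s_i$ be the image of $v_i$ in $\mathcal V_i/\mathcal L_i$. Define

$$\varphi:Z=\{s_i=0\text{ for all }i\}\longrightarrow P.$$

This is an isomorphism on generic fibres. On $Z$, each $v_i$ is a section of $\mathcal L_i$. For $J\ne\emptyset$, the zero scheme of $(v_i)_{i\in J}$ is $T_J=\varphi^{-1}(D_J\times D_J)$.

The open subset where each $\mathcal L_i$ projects isomorphically onto both summands is the scheme $Q$ of (K2). Let $\delta:Y\to Q\subset Z$ be the lifted diagonal.

We need three facts about this construction.

**(a) Regular sequences.** Over a point of $P$ at which exactly the $v_i$ with $i\in J'$ vanish, the fibre of $Z$ is $(\mathbf P^1)^{J'}$. For $J'\ne\emptyset$, this part of $Z$ has dimension at most

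$$2(n-|J'|)+|J'|=2n-|J'|.$$

Thus $\dim Z\le2n-1$ and $\dim T_J\le2n-|J|$.

The scheme $P$ is Cohen–Macaulay of pure dimension $2n-1$, and $D_J\times D_J$ is smooth over $k$. Hence $(s_i)_{i\in I}$ is a regular sequence on $\mathbb P$. Likewise $(s_i)_{i\notin J}$ is a regular sequence on $\mathbb P|_{D_J\times D_J}$, where it defines $T_J$.

**(b) Koszul homology.** For $J\ne\emptyset$, let $\mathcal K_J$ be the Koszul complex on $Z$ of the sections $v_i$ of $\mathcal L_i$, $i\in J$. We claim that it satisfies the hypothesis of Lemma 3.2.

On $\mathbb P$, take the Koszul complex of the sections $v_i\in\mathcal V_i$ for $i\in J$ and $s_i$ for $i\notin J$. By (3) and (a), its homology is $\mathcal O_{T_J}$ in degrees $0$ and $1$, and zero elsewhere.

The surjections $\mathcal V_i^\vee\to\mathcal L_i^\vee$ map this complex to $\mathcal K_J$. After splitting the $\mathcal V_i$ locally, the map is a finite free complex tensored with $\operatorname{Kos}((s_i)_{i\in I})\to\mathcal O_Z$. It is a quasi-isomorphism by (a), which proves the claim.

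**(c) The inverse image of the diagonal.** Over the diagonal, $\mathbb P$ is $Y\times(\mathbf P^1)^I$. There $s_i=t_iz_i$, where $z_i$ defines the point $1$ of the $i$-th factor. The scheme $N_J=\varphi^{-1}(\Delta(D_J))$ is given by

$$t_i=0\quad(i\in J),\qquad t_iz_i=0\quad(i\notin J).$$

Choosing one of $t_i$, $z_i$, $t_iz_i$ for each $i$ always gives a regular sequence along its zero locus. Together with (a), this shows that

$$\mathcal O_{N_\emptyset}=L\varphi^*\mathcal O_\Delta,\qquad\mathcal O_{N_J}=L(\varphi|_{T_J})^*\mathcal O_{\Delta_{D_J}}\quad(J\ne\emptyset),\tag{5}$$

where $\varphi|_{T_J}$ has target $D_J\times D_J$.

The surjection $\mathcal O/(t_iz_i)\to\mathcal O/(t_i)$ has kernel $(\mathcal O/(z_i))(-D_i)$. Tensor these two-term complexes over all $i$. There are no higher Tor sheaves, by the same regularity. Since $\sum D_i$ is principal, we obtain an exact sequence

$$0\to\delta_*\mathcal O_Y\to\mathcal O_{N_\emptyset}\to\bigoplus_{|J|=1}\mathcal O_{N_J}\to\bigoplus_{|J|=2}\mathcal O_{N_J}\to\cdots.\tag{6}$$

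### 6.3. The closed fibre term

Let $\tilde\Gamma$ be the closure of $\Gamma_K$ in $Z$. Put $\mu_\Gamma(\mathcal F)=\mu(Z,\mathcal O_{\tilde\Gamma}\otimes^L\mathcal F)$.

The class of $R\varphi_*\mathcal O_{\tilde\Gamma}$ is $[\mathcal O_\Gamma]$ modulo smaller dimension. So (2), (5) and the projection formula give

$$\mu_\Gamma(\mathcal O_{N_\emptyset})=\theta(\Gamma).$$

Let $E_i$ be the effective Cartier divisor of $v_i$ on $\tilde\Gamma$. For $J\ne\emptyset$, put

$$\Gamma_J=\varphi_*\Bigl(\prod_{i\in J}E_i\cdot[\tilde\Gamma]\Bigr)\in\mathrm{CH}_{n-|J|}(D_J\times D_J).$$

By (b), (5) and Lemma 3.2,

$$\mu_\Gamma(\mathcal O_{N_J})=\operatorname{Tr}(\Gamma_J\mid H^*(D_J)).$$

Choose an alteration $W\to\tilde\Gamma$ as in (J), with projections $a,b:W\to Y$, and pull back the $E_i$ to $W$. The two components of the inclusion $\mathcal L_i\subset\mathcal V_i$ have no common zero. Hence

$$a^*D_i=E_i+A_i,\qquad b^*D_i=E_i+B_i$$

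with $A_i$ and $B_i$ effective and disjoint. Also $e\sum a^*D_i=\operatorname{div}\pi=e\sum b^*D_i$, so $\sum A_i=\sum B_i$.

Apply Proposition 5.1, use the projection formula, and divide by the degree of the alteration. This gives

$$\operatorname{Tr}(\Gamma\mid H^*(Y))+\sum_{J\ne\emptyset}(-1)^{|J|}\operatorname{Tr}(\Gamma_J\mid H^*(D_J))=0.$$

Additivity of $\mu_\Gamma$ in (6) now yields

$$\mu_\Gamma(\delta_*\mathcal O_Y)=\theta(\Gamma)-\operatorname{Tr}(\Gamma\mid H^*(Y_k)).\tag{7}$$

### 6.4. The generic fibre term

It remains to prove

$$\mu_\Gamma(\delta_*\mathcal O_Y)=-\operatorname{Sw}(\Gamma)-\operatorname{Tr}(\Gamma\mid H^*(Y_{\bar K})).\tag{8}$$

The left side is computed on $Q$, whereas (K2) concerns $Q'$. We compare the two.

Write the Eisenstein polynomial of $\pi'$ as $T^e-\pi c(T)$. Its value at $\pi'u$ is

$$\pi\bigl(c(\pi')u^e-c(\pi'u)\bigr)=\pi(u-1)h(u),\qquad h\in O'[u].$$

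Separability gives $h(1)\ne0$. Put

$$R=O'[u^{\pm1}]/(\pi(u-1)h),\qquad R'=O'[u^{\pm1}]/((u-1)h).$$

Choose local equations on $Y$ with $\prod t_i=\pi'$. The unit $u=\prod u_i$ on $Q$ is independent of these choices. Together with the $O'$-structure from the first factor, it defines $Q\to\operatorname{Spec}R$. The equation of $Q'$ becomes $c(\pi')u^e=c(\pi'u)$, so $Q'=Q\otimes_RR'$.

By (J), $Q$ is locally smooth over the spectrum of

$$R[t_1,\dots,t_r,u_1^{\pm1},\dots,u_r^{\pm1}]\big/\bigl(t_1\cdots t_r-\pi',\ u_1\cdots u_r-u\bigr).$$

In particular, $Q$ is flat over $R$. The same charts show that $Q_1=\{u=1\}$ is smooth over $Y$ by the first projection. Its section $\delta_1:Y\to Q_1$ is thus a regular immersion, and $\delta_{1*}\mathcal O_Y$ is perfect on $Q_1$.

Put $\Gamma^\circ=\tilde\Gamma\cap Q$. It is flat over $S$, so it lies in $Q'$. Let $M$ and $M'$ be the derived restrictions of $\mathcal O_{\Gamma^\circ}$ to $Q_1$, taken from $Q$ and from $Q'$ respectively. Then

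$$\mu(Y,L\delta_1^*M)=\mu_\Gamma(\delta_*\mathcal O_Y),\qquad\mu(Y,L\delta_1^*M')=-\operatorname{Sw}(\Gamma),\tag{9}$$

the second equality by (K2) and Lemma 3.1.

By flatness, the periodic free resolution of $R/(u-1)$ computes the homology sheaves of $M$. They are those of

$$\cdots\xrightarrow{\ \pi h\ }\mathcal O_{\Gamma^\circ}\xrightarrow{u-1}\mathcal O_{\Gamma^\circ}\xrightarrow{\ \pi h\ }\mathcal O_{\Gamma^\circ}\xrightarrow{u-1}\mathcal O_{\Gamma^\circ}.$$

For $M'$, replace $\pi h$ by $h$. Since $\Gamma^\circ$ is integral, there are two cases.

*Case 1: $u-1$ is not identically zero on $\Gamma^\circ$.* Then $h(u)=0$ there. Both complexes have homology $\mathcal O_{\Gamma^\circ}/(u-1)$ in even degrees and zero in odd degrees. This sheaf is killed by $h(1)$. By Lemma 3.1 on $Q_1$, the two numbers in (9) agree. Moreover, $\Gamma_K$ misses $Q_{1,K}$, and hence the diagonal. So $\operatorname{Tr}(\Gamma\mid H^*(Y_{\bar K}))=0$, and (8) holds.

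*Case 2: $u=1$ on $\Gamma^\circ$.* Both complexes have zero homology in positive even degrees. In odd degrees their homology is $\mathcal O_{\Gamma^\circ}/\pi h(1)$ and $\mathcal O_{\Gamma^\circ}/h(1)$ respectively. By Lemma 3.1, the first number in (9) minus the second is

$$-\chi\bigl(L\delta_1^*(\mathcal O_{\Gamma^\circ}/\pi)\bigr).$$

This is minus the rank of the perfect $O$-complex $R\Gamma(Y,L\delta_1^*\mathcal O_{\Gamma^\circ})$. Since $Q_{1,K}$ is open and closed in $Y_K\times_KY_K$, that rank is the intersection number $(\Gamma_K\cdot\Delta_{Y_K})$ over $K$. It equals $\operatorname{Tr}(\Gamma\mid H^*(Y_{\bar K}))$ by the Lefschetz trace formula. So (8) holds again.

Equations (7) and (8) give $\theta(\Gamma)=-\operatorname{Art}(\Gamma)$. With §6.1 and Proposition 4.1, this proves Theorem A. ∎

## 7. Group actions

### 7.1. Isolated fixed points

**Lemma 7.1.** *Let $X/S$ be as in Theorem A. If an $S$-endomorphism $g$ has Artinian fixed scheme, then $\theta(\Gamma_g)=\operatorname{length}\mathcal O_{X^g}$.*

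*Proof.* Near a fixed point, the regular scheme $X$ is a hypersurface in a smooth $S$-scheme $U$ of relative dimension $n$. So $X\times X$ is locally a hypersurface in the regular $2n$-dimensional scheme $X\times U$.

In $X\times U$, the diagonal and the graph are regular subschemes of dimension $n$ meeting in an isolated point. Their higher Tor sheaves there vanish. The change of rings sequence for a hypersurface then gives, over $X\times X$, that $\mathcal Tor_1=0$ and $\mathcal Tor_q\simeq\mathcal Tor_{q-2}$ for $q\ge2$. Finally, $\mathcal Tor_0=\mathcal O_{X^g}$. ∎

### 7.2. Proof of Theorem B

Now let $X/\mathbf Z$, $G$ and $V$ be as in §1.3. For each prime $p$, choose $\ell\ne p$ and an isomorphism $\bar{\mathbf Q}_\ell\simeq\mathbf C$. In the Grothendieck group of representations of the Weil group of $\mathbf Q_p$, put

$$N_\eta=\sum_i(-1)^i(H^i(X_{\bar{\mathbf Q}_p})\otimes V)^G,\qquad N_s=\sum_i(-1)^i(H^i(X_{\bar{\mathbf F}_p})\otimes V)^G.$$

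Write $N_\eta=N_u+N_r$, separating the unramified from the ramified irreducible constituents. Let $\mathrm{Fr}$ be geometric Frobenius. The local conductor exponent and local constant are

$$a_p=\dim N_\eta+\operatorname{Sw}N_\eta-\dim N_s,\qquad\varepsilon_p=\varepsilon(N_r)\frac{\det(-\mathrm{Fr}\mid N_u)}{\det(-\mathrm{Fr}\mid N_s)}.$$

Here $\varepsilon(N_r)$ is the local constant of [De] for the standard additive character and the self-dual measure. By definition,

$$A(X,V)=\prod_pp^{a_p},\qquad\varepsilon(X,V)=\varepsilon_\infty\prod_p\varepsilon_p,$$

where the archimedean constant $\varepsilon_\infty$ has absolute value $1$. The next lemma is the equivariant form of the relation between $\varepsilon(X)$ and $A(X)$ used in [CPT1].

**Lemma 7.2.** $|\varepsilon(X,V)|^2=A(X,V)^{d+1}$.

*Proof.* Let $g\in G$, and let $w$ be a Weil group element lifting a positive power of $\mathrm{Fr}$. The alternating trace of $wg$ is rational on both fibres. For the generic fibre this is [Sa1, Theorem 0.1]. For the closed fibre it is a count of points on a twisted form. These traces determine the virtual representations. So replacing $V$ by $V^\vee$ replaces $N_\eta$ and $N_s$ by their complex conjugates.

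Poincaré duality now gives $N_\eta=\bar N_\eta^\vee(-d)$. Put $\nu(N)=\log_p|\det(\mathrm{Fr}\mid N)|$. Then

$$2\nu(N_u)=d\dim N_u.\tag{10}$$

A ramified irreducible representation $\rho$ is an unramified twist of a unitary one. Put $\mathrm{wt}(\rho)=2\nu(\rho)/\dim\rho$. The duality and twisting formulas of [De, §5] give

$$2\log_p|\varepsilon(\rho)|=(\mathrm{wt}(\rho)+1)(\dim\rho+\operatorname{Sw}\rho).$$

The involution $\rho\mapsto\bar\rho^\vee(-d)$ preserves $N_r$, dimensions and Swan conductors. It sends $\mathrm{wt}$ to $2d-\mathrm{wt}$. Hence

$$2\log_p|\varepsilon(N_r)|=(d+1)(\dim N_r+\operatorname{Sw}N_r).\tag{11}$$

Finally, consider the localization sequence for the closed fibre of $X$ over the strict henselization of $\mathbf Z_p$. By purity and duality, cohomology with supports contributes $\bar N_s^\vee(-d-1)$. By Hochschild–Serre for inertia, the generic fibre contributes $N_u-N_u(-1)$. Thus

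$$N_s-\bar N_s^\vee(-d-1)=N_u-N_u(-1).$$

Applying $\nu$ gives

$$2\nu(N_s)=(d+1)\dim N_s-\dim N_u.\tag{12}$$

Equations (10)–(12) give $2\log_p|\varepsilon_p|=(d+1)a_p$. ∎

Base change from $\mathbf Z$ to the Witt vectors of $\bar{\mathbf F}_p$ preserves regularity and the lengths of finite $p$-primary modules. Write $\theta_p$ and $\operatorname{Art}_p$ for the invariants after this base change. Then $\Theta(g)=\sum_p\theta_p(\Gamma_g)\log p$.

Averaging over $G$ and applying Theorem A, we get

$$a_p=\frac1{|G|}\sum_g\psi(g)\operatorname{Art}_p(\Gamma_g)=-\frac1{|G|}\sum_g\psi(g)\theta_p(\Gamma_g).$$

This proves the formula for $A(X,V)$. By Lemma 7.2,

$$-\log|\varepsilon(X,V)|=\frac{d+1}{2|G|}\sum_g\psi(g)\Theta(g).$$

The unconditional arithmetic Riemann–Roch computation of [CPT1, §§2–3] states that

$$\sum_{i=0}^d(-1)^i\chi_Q(\lambda^i\Omega)=(-1)^{d+1}\frac{d+1}2\sum_p\deg c_{d+1}^{X_p}(\Omega^1_{X/\mathbf Z})\log p.$$

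By (K1), the right side is $\frac{d+1}2\Theta(1)$. Substituting this for the term $g=1$ gives the second formula of Theorem B. The last assertion follows from Lemma 7.1. ∎

### 7.3. Artin characters

**Corollary C.** *Let $X/S$ be as in Theorem A. Let a finite group $G$ act on $X$ over $S$, with $X^g$ Artinian for every $g\ne1$. Define*

$$a(g)=-\operatorname{length}\mathcal O_{X^g}\quad(g\ne1),\qquad a(1)=-\sum_{g\ne1}a(g).$$

*Then $a$ is the character of a $\mathbf Q_\ell[G]$-module, for every $\ell\ne p$.*

*Proof.* The function $\beta(g)=\operatorname{Art}(\Gamma_g)$ is a virtual $\mathbf Q_\ell$-character. To see this for the Swan term, semisimplify the cohomology under $G\times\operatorname{Gal}(\bar K/K)$. The Galois action then has finite image, by the monodromy theorem. Tensor with the Swan representation, which is defined over $\mathbf Q_\ell$ [Se], and take Galois invariants.

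By Theorem A and Lemma 7.1, $a=\beta-\langle\beta,1\rangle\,\mathrm{reg}_G$. So $a$ is also a virtual $\mathbf Q_\ell$-character. For every irreducible complex character $\xi$,

$$\langle a,\xi\rangle=\frac1{|G|}\sum_{g\ne1}\operatorname{length}(\mathcal O_{X^g})\bigl(\xi(1)-\operatorname{Re}\xi(g)\bigr)\ge0.$$

Hence $a$ is the character of a module. ∎

This is a global form, summed over the fixed points, of Serre's conjecture on Artin characters [Se]. The conjecture for a single regular local ring is known in dimension two [KS3] and in equal characteristic $p$ [Abe]. We do not prove it here.
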